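\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mydef}{DEFINITION}
\newtheorem{thm}{THEOREM}
\newtheorem{cor}{COROLLARY}
\newtheorem{lem}{Lemma}
\newcommand\R{{\mathbb R}}
\newcommand\eps{\varepsilon}
\newcommand\cL{{\mathcal L}}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cX{{\mathcal X}}
\newcommand\cM{{\mathcal M}}
\newcommand\one{{\mathbf 1}}
\newcommand\diam{\operatorname{diam}}

\begin{document}
\title{\bf The Ground State Energy of a Dilute Bose Gas in Potentials that Bind Molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a three dimensional Bose gas whose pair potential may be attractive enough to form bound states. We assume that clusters of $k$ atoms have the lowest energy per atom, and that this survives a weak extra attraction in larger clusters. We prove that the scattering length $a$ of two such molecules is positive, and that the ground state energy per atom at small density $\rho$ is
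\[
\frac{E_k}{k}+\frac{4\pi a\rho}{k^3}\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3/k}+O(\rho^{1/2+\eta})\Big),
\]
where $E_k$ is the energy of one molecule and $\eta>0$. We give explicit potentials with $k=4$. The case $k=1$ replaces the error terms in Yin's bounds for partly attractive potentials by the Lee--Huang--Yang term.
\end{abstract}

\section{Introduction and main theorems}
For bosons with a non-negative pair potential of scattering length $a$, Dyson \cite{Dy} and Lieb and Yngvason \cite{LY} proved that the ground state energy per particle is $4\pi a\rho(1+o(1))$ at low density (we set $\hbar=2m=1$). The correction predicted by Lee, Huang and Yang \cite{LHY} is now known as well: for some $\eta>0$,
\begin{equation}\label{lhy}
e(\rho)=4\pi a\rho\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+O(\rho^{1/2+\eta})\Big).
\end{equation}
We shall use (\ref{lhy}) for bounded, non-negative, radial potentials of compact support. For these the lower bound is \cite[II, Theorem 1.3]{FS} and the upper bound is \cite[Theorem 1.1]{BCS}, which improves on \cite{YY}. Upper bounds for hard spheres and general repulsive potentials were obtained recently in \cite{BB}.

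Much less is known in the presence of attraction. Lieb and Yngvason conjectured that the leading term is unchanged if $a>0$ and there are no $N$-body bound states. Lee \cite{Lee} and Yin \cite{Yin} proved this for potentials with a small negative part. Yin's relative errors are $(\rho a^3)^{1/4}$ in the upper bound and $(\rho a^3)^{1/17}$ in the lower bound. Seiringer \cite{Se} showed that the absence of bound states forces $a\ge0$. If bound states exist, which can happen with $a>0$ and no two-body binding \cite{Ba}, even the leading term of (\ref{lhy}) is wrong. When the atoms form molecules, one expects (\ref{lhy}) to hold for the molecules instead. Leyronas and Combescot \cite{LC} found this diagrammatically for dimers of fermions.

In this paper we allow bound states, and prove the two-term formula for bosonic atoms that form molecules of any size $k\ge1$. The molecules are not put in by hand: they can break up and exchange atoms.

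Let $v$ be radial, bounded from below and of compact support. A hard core is allowed: for some $r_c\geq 0$, $v=+\infty$ on $|x|<r_c$ and $v$ is locally integrable on $|x|>r_c$. The Hamiltonian
\begin{equation}
H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j}v(x_i-x_j)
\end{equation}
is defined by its quadratic form, which we write as $H_N[\psi]$. Let $E_N$ be the bottom of its spectrum on $\R^{3N}$. Let $e(\rho)$ be the ground state energy per atom on a torus $\Lambda$ of side $L$, in the limit $L\to\infty$, $N/L^3\to\rho$. Given $k$, put
\[
K_N=H_N-\frac{N}{k}E_k,\qquad n_i(\ell)=\#\{j:|x_j-x_i|\le\ell\},\qquad D_\ell=\sum_i\big(n_i(\ell)-k\big)_+ .
\]
The count $n_i(\ell)$ includes $j=i$.

\begin{mydef}[Saturation]
The potential $v$ is $k$-saturated if
\begin{enumerate}
\item[(i)] $E_j/j>E_k/k$ for $1\le j<k$;
\item[(ii)] for every $\ell$ there is $c_\ell>0$ such that $K_N\ge c_\ell D_\ell$ on $\R^{3N}$ for all $N$.
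\end{enumerate}
\end{mydef}

Note: The inequalities $K_N\ge0$ are necessary for $e(\rho)\to E_k/k$ as $\rho\to0$, as a dilute array of $N$-atom clusters shows. Saturation asks that they hold with room to spare. For $k=1$ it says that $v$ has no $N$-body bound states, and that no sufficiently shallow well of a given range creates any.

We describe $k$ atoms by their centre of mass $z$ and internal coordinates $\xi$, so that $K_k=-k^{-1}\Delta_z+h$. By (i) and the HVZ theorem, $0$ is a simple isolated eigenvalue of $h$. Its normalized eigenfunction $\varphi\ge0$ is symmetric, rotation invariant and exponentially decaying \cite{Ag,CFKS}. For $k=1$ there is no $\xi$, and $\varphi=1$.

Let $K$ be $K_{2k}$ with the centre of mass removed. It acts on $\cX=\{X\in\R^{6k}:\sum x_i=0\}$. For a partition $P$ of the $2k$ atoms into two $k$-sets, put $y=y_P=z_1-z_2$ and $\varphi_P=\varphi(\xi_1)\varphi(\xi_2)$.

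\begin{mydef}[Scattering length]
The scattering length of two molecules is the number $a$ for which $KF=0$ has a solution of the form
\begin{equation}\label{F}
F=\sum_P\varphi_P\Big(1-\frac{a}{\max\{1,|y_P|\}}\Big)+F',
\end{equation}
with $F'$ rapidly decreasing, that is, $(1+|X|)^pF'\in L^2$ for all $p$.
\end{mydef}

The appendix shows that $a$ and $F$ exist and are unique when $v$ is $k$-saturated. For $k=1$, $a$ is the usual scattering length of $v$.

\begin{thm}
Let $v$ be $k$-saturated. Then $a>0$, and there is $\eta>0$ such that, as $\rho\to0$,
\begin{equation}\label{main}
e(\rho)=\frac{E_k}{k}+\frac{4\pi a\rho}{k^3}\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3/k}+O(\rho^{1/2+\eta})\Big).
\end{equation}
\end{thm}

The next theorem gives explicit potentials that bind and satisfy the hypothesis.

\begin{thm}
Let $u(x)=-1$ for $\big||x|-1\big|\le\sigma$, $u(x)=\alpha$ at the other points of the ball $|x|\le6$, and $u(x)=0$ outside this ball. If $\sigma>0$ is small and $\alpha$ is large, then $v=\lambda u$ is $4$-saturated for all sufficiently large $\lambda$.
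\end{thm}

For $k=1$, Theorem 1 has the following consequence.

\begin{cor}
Let $v_+\ge0$ be bounded below by a positive constant near the origin, and let $H_N^+$ be its Hamiltonian. If $H_N\ge\eps H_N^+$ for some $\eps>0$ and all $N$, then $v$ is $1$-saturated and (\ref{lhy}) holds.

In particular, let $v=v_+-\lambda u$ with $u\ge0$ bounded, and let $\lambda_c$ be the supremum of the $\lambda$ for which all $H_N$ are non-negative. Then (\ref{lhy}) holds for $0\le\lambda<\lambda_c$, and it fails for $\lambda>\lambda_c$.
\end{cor}
\begin{proof}
With the potential $v_+$, the Neumann energy of $n$ atoms in a cube of side $2\ell$ is at least $c_\ell n(n-1)$. Indeed, it is positive for each $n\geq2$, and for large $n$ the pigeonhole principle gives $cn^2$ pairs inside the core. Averaging over translations of a grid of cubes gives $H_N^+\ge c_\ell' D_\ell$. This proves the first claim. For $\lambda<\lambda'<\lambda_c$ we have $H_N\ge(1-\lambda/\lambda')H_N^+$. For $\lambda>\lambda_c$ some $E_N$ is negative, so $\limsup_{\rho\to0}e(\rho)<0$.
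\end{proof}

Remark: The splitting of $H_N$ in the proof of \cite[Theorem 2]{Yin} shows that $H_N\ge\eps H_N^+$ under the hypotheses of that theorem, so Corollary 1 contains it. We do not treat potentials at which saturation just fails, such as $\lambda=\lambda_c$, nor self-bound liquids. In particular, we do not claim the conjecture of \cite{LY} at the binding threshold.

Apart from (\ref{lhy}), the proofs use IMS localization \cite{CFKS}, Dyson's lemma \cite{Dy}, and the decay estimates of Agmon \cite{Ag} and Combes and Thomas \cite{CT}. The idea of treating square roots of densities as subsolutions is due to M. and T. Hoffmann-Ostenhof \cite{HO}. Lieb and Seiringer \cite{LS} used the ground state equation to bound triple collisions in the Gross--Pitaevskii limit.

\section{Proofs}
Except in the proof of Theorem 2, we choose the unit of length so that all potentials vanish for $|x|>1$. Constants $c,C$ never depend on $N$, $L$ or the chemical potential $\nu$ below. The lowest energy of a permutation invariant Schr\"odinger operator is the bosonic one. So all lower bounds also apply to non-symmetric functions, and to functions of additional \emph{spectator} variables. For a set $S$ of atoms, $d_S$ is its distance from the other atoms.

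Fix a smooth non-decreasing $\theta$ that equals $0$ on $(-\infty,0]$ and $\pi/2$ on $[1,\infty)$, and put
\[
\Gamma(t;t_1,t_0)=\sin\theta\Big(\frac{t-t_0}{t_1-t_0}\Big).
\]
This cutoff is $1$ at and beyond $t_1$, and $0$ at and beyond $t_0$.

For $\sum\chi_\omega^2=1$, the IMS formula reads $H=\sum\chi_\omega H\chi_\omega-\sum|\nabla\chi_\omega|^2$. We call the last sum the \emph{cost}. To \emph{toss a coin with amplitude} $f=\sin\phi$ means to use the partition $(\sin\phi,\cos\phi)$, whose cost is $|\nabla\phi|^2$. The costs of successive coins add. By Schwarz's inequality, merging several outcomes into $(\sum\chi_\omega^2)^{1/2}$ does not increase the cost. Hence a product of amplitudes costs at most the sum of the costs of its factors. A coin is \emph{active} where $f>0$ and \emph{sure} where $f=1$.

\subsection{Proof of Theorem 1}
We compare the gas with a gas of indestructible molecules that repel each other. Triple collisions are rare in both ground states, and we delete them. On each remaining close pair of molecules we apply an isometry that turns one scattering solution into the other. This converts each ground state into a trial state for the other gas.

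We first state three lemmas, which are proved in the next three subsections.

\begin{lem}
On $\R^{3N}$, for all $N$, $x\in\R^3$ and $\ell\ge1$:
\begin{enumerate}
\item[(a)] $K_N\ge c$ if $k\nmid N$;
\item[(b)] $K_N\ge c\sum_i(1+|x_i-x|)^{-2}$;
\item[(c)] $K_N\ge cN^{-1}(1+t)^{-2}$, where $t=t(X)$ is the least diameter of a set of $k+1$ atoms;
\item[(d)] $K_N\ge c\ell^{-3}\#\{i:n_i(\ell)>k\}$;
\item[(e)] $\#\{i:n_i(\ell)<k\}\le CK_N+Ce^{-c\ell}N$.
\end{enumerate}
\end{lem}

Suppose the atoms are confined to cubes of side $\ell/2$ and total volume $V$. Then at most $8kV/\ell^3$ of them have $n_i(\ell)\le k$. With $\ell^3=c/\lambda$ and $\lambda$ small, (d) gives
\begin{equation}\label{super}
K_N\ge\lambda N-C\lambda^2V .
\end{equation}
Let $p(\nu)=\sup_\rho\rho\,(\nu+E_k/k-e(\rho))$. The appendix shows that $p(\nu)\le C\nu^2$ for small $\nu\geq0$, and that on the torus
\begin{equation}\label{torus}
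K_N\ge(\nu-C/L)N-p(\nu)(L+6)^3 .
\end{equation}

Fix a small $\nu>0$ and let $L$ be large. By (\ref{torus}) with $2\nu$, the lowest energy $\mathcal E$ of $K_N-\nu N$ over all $N$ is attained, with $N\le C\nu L^3$. Moreover $\mathcal E/L^3\to-p(\nu)$. Thus
\[
\cL_N=K_N-\nu N-\mathcal E\ge0\qquad\text{for every }N .
\]
Let $\Psi\ge0$ be a normalized, symmetric, translation invariant minimizer. One is obtained by normalizing $(\sum|\Psi_\alpha|^2)^{1/2}$, summed over an orthonormal basis of ground states with a minimizing $N$. Probabilities and expectations $\langle\cdot\rangle$ refer to $\Psi^2$. For $X\in\Lambda^n$ put
\[
\Phi_n(X)=\sqrt{N!/(N-n)!}\;\Psi(X,\cdot)\in L^2(\Lambda^{N-n}),\qquad\rho_n(X)=\|\Phi_n(X)\|^2,
\]
and $\Phi_n=0$ if $n>N$. We use the notation
\[
R=(\log\nu)^2,\qquad s=\nu^{-1/9},\qquad[f]=\sup_{X_0}\int_{B(X_0,1)}f .
\]
We write $A\prec B$ if, for every $\eps>0$, $A\le\nu^{-\eps}B+\nu^{1/\eps}$ when $\nu$ is small and then $L$ is large, uniformly in positions and radii. Thus $R^C\prec1$. A quantity $A$ is \emph{negligible} if $|A|\prec0$; an example is $e^{-cR}$.

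A \emph{component} of a configuration is a connected component of the graph that joins atoms at distance at most $R$. For a partition $P$ of $n$ atoms into $k$-sets, let $\cM_P$ be the set of configurations in which each block is collapsed to a point, and let $\delta_P$ be the distance to $\cM_P$. Put $\delta=\min_P\delta_P$, $R_1=n^2R$, and
\[
T=\{\delta\le R_1\},\qquad\zeta=\Gamma\Big(\sum_P\Gamma(\delta_P;R_1,2R_1);1,0\Big).
\]
If $k\nmid n$, then $T$ is empty. If all components of $X$ have sizes divisible by $k$, then $X$ is an interior point of $T$.

\begin{lem}
Let $x\in\Lambda$ and let $n$ be fixed.
\begin{enumerate}
\item[(a)] For $1\le r\le\nu^{-1/2}/4$, the number of atoms in $B(x,r)$ is at most $R^{14}(1+r^2\nu^{1/2})$, except with negligible probability. Its moments are bounded by powers of $1/\nu$.
\item[(b)] If $k\nmid n$, the probability that a component of $n$ atoms meets $B(x,1)$ is negligible.
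\item[(c)] $[\rho_n]\prec\nu^{\lceil n/k\rceil}$ and $[\rho_n\one_{T^c}]\prec\nu^{\lceil(n+1)/k\rceil}$.
\end{enumerate}
\end{lem}

By (a) and Schwarz's inequality, events of negligible probability can be ignored when we count tuples of atoms in such balls.

For $n=2k$, let $y$ refer to the nearest $\cM_P$. On $\{\delta<2R_1\}$ this $P$ is unique unless $|X|\le CR$. Put $\Omega=\{X\in\cX:\delta<2R_1,\ |y|<s\}$ and $\kappa=\Gamma(|y|;3s/4,7s/8)$. For $\psi$ vanishing at $\delta=2R_1$, define
\[
\cD[\psi]=K[\kappa\psi]+s^{-2}\|\psi\|^2_{L^2(\Omega)} .
\]
Finally, let $\Phi=\Phi_{2k}\prod_{i\le2k<j}\Gamma(|x_i-x_j|;2,1)$.

\begin{lem}
There is $b\in L^2(\Lambda^{N-2k})$ with $\|b\|^2\prec\nu^2$ and $\cD[\zeta(\Phi-Fb)]\prec s^3\nu^3$.
\end{lem}

\begin{proof}[Proof of Theorem 1]
\emph{Step 1: The two models.} Model I is the given gas. Let $w$ be a positive multiple of the characteristic function of a ball, with scattering length $a_w$ and scattering solution $f_w$. Model II consists of bosonic molecules with coordinates $(z_i,\xi_i)$, chemical potential $k\nu$ per molecule, and Hamiltonian
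\[
\sum_i\big(-k^{-1}\Delta_{z_i}+h_i\big)+k^{-1}\sum_{i<j}w(z_i-z_j).
\]
Its scattering solution is $F=\varphi_Pf_w(y)$, where $P$ is now the given partition into molecules. Its ground state is $\prod\varphi(\xi_i)$ times a ground state of point particles with potential $w$ and chemical potential $k^2\nu$. By the proof of Corollary 1, $w$ is $1$-saturated, so Lemmas 2 and 3 apply to the point particles. Since $\varphi$ decays exponentially, the bounds that we use below hold in both models.

Let $\{A,B\}=\{{\rm I},{\rm II}\}$, and suppose that the scattering lengths satisfy $a_B\le a_A$. We claim that
\begin{equation}\label{claim}
p_A(\nu)-p_B(\nu)\prec s^4\nu^3+s\vartheta^2\nu^2,\qquad\vartheta=s^{-3}+(a_A-a_B)/s .
\end{equation}

This implies the theorem. Indeed, $p_{\rm II}$ is the Legendre transform of $\rho k^{-2}e_w(\rho/k)$, where $e_w$ is the energy per particle for $w$. So $p_{\rm II}\sim k^3\nu^2/(16\pi a_w)$. If $a\le0$, then (\ref{claim}) gives $p_{\rm I}\ge p_{\rm II}-o(\nu^2)$ for arbitrarily small $a_w$, contradicting $p_{\rm I}\le C\nu^2$. Hence $a>0$.

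We may therefore choose $a_w=a$. Then (\ref{claim}) holds in both directions and gives $|p_{\rm I}-p_{\rm II}|\prec\nu^{23/9}$. The energy densities are convex, and the suprema in the inverse Legendre transforms are attained at $\nu=O(\rho)$. Thus, for every $\eps>0$,
\[
e(\rho)=E_k/k+k^{-2}e_w(\rho/k)+O(\rho^{14/9-\eps}).
\]
Since $14/9>3/2$, (\ref{main}) follows from (\ref{lhy}) for $w$. It remains to prove (\ref{claim}).

\emph{Step 2: An isometry for one pair.} We regard bosonic wave functions as functions of unordered configurations. The parts $|y|>s/16$ of $\Omega_A$ and $\Omega_B$ are then the same measure space and carry the same potential. Let $K_A$ be the operator $K$ of model $A$. Let $q_A$ be its energy integral over $\Omega_A$, with no boundary condition at $|y|=s$.

Let $F_A$ be $\zeta F$, with the difference $F-\varphi_P(1-a_A/|y|)$ cut off between $|y|=s/16$ and $s/8$. Define $F_B$ likewise. By (\ref{F}), (\ref{id}) and (\ref{gap}), $\cD[F_A-\zeta F]$ and $\|K_AF_A\|_{L^2(\Omega_A)}$ are negligible. Also $\big|\|F_A\|^2-\|F_B\|^2\big|\prec s^3\vartheta$. Put
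\[
\widetilde F=F_B+\zeta\varphi_P\,\omega(y),\qquad\omega(y)=(a_B-a_A)\frac{\Gamma(|y|;s/2,s/4)}{|y|}+t\,\omega_0(y/s),
\]
where $\omega_0\ge0$ is a fixed smooth radial bump supported in $1/4<|y|<1/2$. The derivative of $\|\widetilde F\|^2$ in $t$ is of order $s^3$. So there is $t$ with $|t|\prec\vartheta$ and $\|\widetilde F\|=\|F_A\|$. Then $\widetilde F=F_A$ for $|y|\ge s/2$, and
\begin{equation}\label{Ft}
\|K_B\widetilde F\|^2\prec\vartheta^2/s,\qquad\langle\kappa\widetilde F,K_B\widetilde F\rangle\prec s\vartheta^2 .
\end{equation}
Here we used $|\Delta\omega|\prec\vartheta/s^2$ and Green's formula, which gives
\[
\int(1-a_B/|y|)(-\Delta\omega)\,dy=4\pi(a_B-a_A)\le0 .
\]

With $g=\Gamma(|y|;s/4,s/8)$, define isometries $J,U:L^2(\Omega_A)\to L^2(\Omega_B)\oplus L^2(\Omega_A)$ by
\[
J\psi=\big(g\psi,\sqrt{1-g^2}\,\psi\big),\qquad\phi=JF_A-(\widetilde F,0),\qquad U=\Big(1-2\frac{|\phi\rangle\langle\phi|}{\|\phi\|^2}\Big)J .
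\]
Since the norms agree, $UF_A=(\widetilde F,0)$. Since $\phi$ is supported in $|y|\le s/2$, $U$ acts separately on the two sides of $|y|=s/2$, and $U\psi=(\psi,0)$ on the outer side.

Let $\widehat K=K_B\oplus K_A\ge0$ and $\widehat q=q_B\oplus q_A$. We have $\|\phi\|^2\ge cs^3$ and, by (\ref{id}), $\widehat K[\phi]\le Cs$. With the IMS formula for $J$, this gives $\widehat K[U\kappa\psi]\le C\cD[\psi]$.

The form $\mathcal B(\psi,\psi')=\widehat q(U\psi,U\psi')-q_A(\psi,\psi')$ depends only on restrictions to $|y|\le s/2$. We may therefore multiply its arguments by $\kappa$ and integrate by parts. This yields
\[
\mathcal B(\psi,\psi)\le C\cD[\psi],\qquad\mathcal B(\psi,F_A)=\langle U\kappa\psi,(K_B\widetilde F,0)\rangle-\langle\kappa\psi,K_AF_A\rangle .
\]
Write $\psi=(\psi-bF_A)+bF_A$ and use (\ref{Ft}) and Schwarz's inequality. For every number $b$ we obtain
\begin{equation}\label{gate}
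\widehat q[U\psi]-q_A[\psi]\le C\cD[\psi-bF_A]+\tau|b|^2,\qquad0\le\tau\prec s\vartheta^2 .
\end{equation}

\emph{Step 3: Deleting triple collisions.} Let $\Psi$ be the ground state of model $A$. A \emph{group} is a set $S$ of $k$ or $2k$ atoms. In model II it consists of one or two molecules, and $d_S$ is measured between centres. For each group, toss a coin with amplitude
\[
\zeta\,\Gamma(d_S;20s,10s)\quad(|S|=k),\qquad\zeta\,\Gamma(\diam S;30s,40s)\,\Gamma(d_S;60s,50s)\quad(|S|=2k).
\]
Active groups are nested or disjoint, and the maximal selected groups are at least $10s$ from all other atoms. We keep the union $I$ of the selected groups and make the other atoms spectators. We merge all outcomes with the same $I$ into one function $\chi_I$.

Call an atom \emph{safe} if it belongs to a group that is sure in a neighbourhood of the configuration. Call it \emph{crowded} if $n_i(200s)>2k$. By Lemma 2(b), we may assume that the nearby components with fewer than $3k$ atoms have $k$ or $2k$ atoms. Then every atom that is not crowded is safe. A crowded atom belongs to one of three disjoint $k$-sets of diameter at most $3kR$, all within distance $201s$ of it. By Lemma 2(c), the expected number of crowded atoms per unit volume is therefore
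\begin{equation}\label{crowd}
\prec s^6\nu^3 .
\end{equation}
By Lemma 2(a), the same bound holds for $2k$-tuples of diameter $O(s)$ that contain a crowded atom.

If all atoms of a group are safe, then locally its coin is either sure or has no influence on $I$. So it adds nothing to the cost of the $\chi_I$. Every other active group costs at most $Cs^{-2}$, apart from the cost of the factor $\zeta$, which is negligible by Lemma 2(b). The spectators do not interact with the kept atoms, and their energy is at least $-CN/L$ by (\ref{torus}). Hence passing to the kept atoms raises the energy per volume, including the chemical potential term, by
\begin{equation}\label{del}
\prec(s^{-2}+\nu)s^6\nu^3\prec s^4\nu^3 .
\end{equation}

\emph{Step 4: Changing the model.} A kept configuration decomposes uniquely into single molecules and \emph{close pairs}, the latter described by a centre and a point of $\Omega_A$. The centres of single molecules are at least $s$ apart. The centre of a close pair is more than $5s$ from all other centres.

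For given numbers of singles and pairs, these conditions define, up to ordering, a product set with one factor $\Omega_A$ for each pair. On it the energy is the sum of the forms $K_k$ of the singles, the centre of mass energies of the pairs, and their forms $q_A$. Only $\Omega_A$ and $q_A$ depend on the model.

Apply $U$ in every factor $\Omega_A$, and declare the pairs that go to the second summand to be spectators. This preserves the norm. The result lies in the form domain of model $B$. Indeed, it vanishes on all boundaries of the product sets except those where some $|y|$ equals $s$. There the traces from the two sides agree, because $U$ is the identity near $|y|=s$.

The isometries act on different variables, so the only change in the energy is that each $q_A[\psi]$ becomes $\widehat q[U\psi]$. The energy of the spectator pairs is non-negative, and we drop it. Their loss raises the chemical potential term by $\prec\nu\cdot s^3\nu^2$ per volume.

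It remains to sum (\ref{gate}) over all close pairs. Fix $2k$ atoms $S$ with centre $0$ and internal configuration $X\in\Omega_A$. Fix also the positions $Y$ of all other atoms, and put $\psi=\zeta\Phi(\cdot)(Y)$. The set $S$ is a close pair of $I$ only if $S$ itself was selected. In that case $\chi_I=\zeta\chi_I'$ and $\chi_I\Phi_{2k}=\chi_I'\psi$. The $\chi_I'$ belong to a partition of unity whose cost in the variable $X$ is at most $Cs^{-2}$, since only boundedly many active groups lie within $60s$ of $S$. Let $b$ be as in Lemma 3.

If no point of $Y$ is within $70s$ of the origin, the $\chi_I'$ do not depend on $X$. We then use (\ref{gate}) with the numbers $\chi_I'b(Y)$. Otherwise we use (\ref{gate}) with the number $0$. In this case the IMS formula, $K_A\geq0$ and $\cD[F_A]\le Cs^{-2}\|F_A\|^2$ give
\[
\sum_I\cD[\chi_I'\psi]\le C\cD[\psi]\le C\cD[\psi-b(Y)F_A]+Cs^{-2}\|\psi\|^2 .
\]
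Integrate over $Y$, and use Lemma 3 and (\ref{crowd}). The sum of the errors per volume is
\[
\prec s^3\nu^3+s\vartheta^2\nu^2+s^{-2}s^6\nu^3 .
\]
Together with (\ref{del}) and the variational principle for model $B$, this proves (\ref{claim}).
\end{proof}

\subsection{Proof of Lemma 1}
\begin{proof}
We use two facts. The spectral gap of $h$ and the decay of $\varphi$ give, for a $k$-set $S$ and large $t$,
\begin{equation}\label{stretch}
\one(\diam S>t)\le C\big(h+e^{-ct}\one(\diam S\le t)\big).
\end{equation}
Next, let $f\in H^1(\R^3)$ vanish on unit balls around finitely many points, and let $d$ be the distance to these points. Dyson's lemma, which follows by radial integration in the Voronoi cells, states that
\begin{equation}\label{dyson}
\int|\nabla f|^2\ge c\ell^{-3}\int_{d\le\ell}|f|^2\qquad(\ell\geq1).
\end{equation}

For $t_0\ge1$ and a set $S$ of atoms, put
\begin{equation}\label{coin}
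m_S=\max\{t_0,\diam S\},\qquad f_S=\Gamma(d_S/m_S;2,1).
\end{equation}
The active sets are nested or disjoint. The cost of $f_S$ is at most $Cm_S^{-2}\one(m_S<d_S<2m_S)$.

First toss these coins for all $S$ with $|S|<k$. The total cost is at most $CN/t_0^2$. The maximal selected sets interact with nothing else, and by (i) they have energy at least some $g>0$ per atom. The remaining atoms have non-negative energy. If $S$ is not sure, adding the nearest atom to it at most triples $m_S$. So every atom lies in a sure set or in a $k$-set of diameter at most $t_1=3^kt_0$. Fixing $t_0$ large, we get
\begin{equation}\label{frag}
K_N\ge\tfrac12gN-g\,\#\{\text{atoms in a $k$-set of diameter}\le t_1\}.
\end{equation}

Now start again, with $t_1$ in place of $t_0$, and toss the coins (\ref{coin}) for the $k$-sets only. An outcome is a family $\omega$ of disjoint $k$-sets, which leaves $N_\omega=N-k|\omega|$ atoms. Let $K_S$ be $K_k$ acting on $S$. We claim that
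\begin{equation}\label{coer}
\mathcal T:=\sum_\omega\chi_\omega\Big(\sum_{S\in\omega}K_S+N_\omega\Big)\chi_\omega\le CK_N .
\end{equation}
Apply (\ref{frag}) to the $N_\omega$ atoms. A $k$-set of diameter at most $t_1$ that is not selected has $d_S<2t_1$. Hence $K_N\ge c\mathcal T-CD_{3t_1}-\text{cost}$.

Let $t_2$ be large. The sets with $m_S\le t_2$ cost at most $CD_{3t_2}$. For the other sets we insert $\sum\chi_\omega^2=1$. Those not in $\omega$ cost at most $Ct_2^{-2}N_\omega$. For $S\in\omega$, let $d'$ be the distance from the centre of $S$ to the other atoms. The cost of $S$ is at most
\begin{equation}\label{dyad}
C\sum_{t=t_2,2t_2,4t_2,\dots}t^{-2}\,\one(\diam S>t)\,\one(d'\le6t).
\end{equation}
Use (\ref{stretch}) at fixed centre. In the resulting term with $e^{-ct}$, any given atom of $S$ is within $7t$ of an atom outside $S$. Since $\chi_\omega=0$ for $d_S\le1$, we can apply (\ref{dyson}) to translations of $S$. So (\ref{dyad}) is bounded by $Ct_2^{-2}K_S$ on the range of $\chi_\omega$. For large $t_2$ we obtain $K_N\ge c\mathcal T-CD_{3t_2}$, and (ii) gives (\ref{coer}).

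All five statements follow from (\ref{coer}). For (a), note that $N_\omega\ge1$. In the others, $N_\omega$ accounts for the atoms that are not selected. For $i\in S\in\omega$, (b) and (c) follow from Hardy's inequality for translations of $S$, applied to $|x_i-x|^{-2}$ and to $|x_i-x_j|^{-2}$ with $j\notin S$. Likewise (d) follows from (\ref{dyson}), and (e) from (\ref{stretch}).
\end{proof}

\subsection{Proof of Lemma 2}
Any fixed number of balls with radii small compared with $L$ lie well inside a fundamental cube of the torus. So Lemma 1 applies to atoms confined to such balls. Put $M_n=[\rho_n]$ and $M_0=1$. Since $\cL_N\Psi=0$, every real Lipschitz function $G$ satisfies
\begin{equation}\label{gs}
\cL_N[G\Psi]=\langle|\nabla G|^2\rangle .
\end{equation}

\emph{Step 1: A local lower bound.} Fix $n$ points of $\Lambda$, and let $d(x)$ be the distance to the nearest one. We claim that, for all $N\le L^3$,
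\begin{equation}\label{loc}
\cL_N\ge\frac cnW-\nu_*,\qquad W=\sum_i\frac{\one(d(x_i)\le\nu^{-1/2})}{(1+d(x_i))^2},\qquad\nu_*=C_nR^{12}\nu^{1/2},
\end{equation}
with $c$ independent of $n$.

Call an atom \emph{regular} if $n_i(R)=n_i(5R)=k$. Let $N(\Sigma)$ be the number of atoms in a region $\Sigma$, and let $\mathcal I(\Sigma)$ be the sum of $n_i(1)$ over the irregular ones. Lemma 1(d), (e) and condition (ii) give $\mathcal I(\R^3)\le CR^3K_N+Ce^{-cR}N$.

Put $B_r=\{d\le r\}$. Let $r_0=R^4\nu^{-1/2}\le r\le L/(20n)$ and $5r/4\le r'\le7r/4$, and write $\hat d=\nu^{1/2}(d-r')$. First select $k$-sets $S$, with centres $z_S$, using the amplitudes
\[
\Gamma(\diam S;2R,3R)\,\Gamma(d_S;4R,3R)\,\Gamma(|\hat d(z_S)|;2,3).
\]
Active sets are disjoint. Then declare each selected set and each remaining atom to be \emph{inside} with amplitude $\Gamma(\hat d;0,1)$, evaluated at its centre.

For an active set that contains a regular atom, the first two factors equal $1$. So the total cost is at most $C(\nu N(\Sigma)+\mathcal I(\Sigma))$, where $\Sigma=\{|\hat d|\le4\}$. For the same reason, an inside atom can interact with an outside atom only if both are irregular and lie in $\Sigma$. These interactions are therefore at least $-C\mathcal I(\Sigma)$.

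For the outside atoms we use $\cL\ge0$. The inside atoms lie in $B_{2r}$ and include all atoms in $B_{r+5R}$. For them we combine Lemma 1(b), the bound on $\mathcal I$, and (\ref{super}) with $\lambda=9\nu$. Put $\mathcal G(r)=cR^{-3}\mathcal I(B_r)+\nu N(B_r)$. Averaged over $r'$, the errors are at most $CR^3\nu^{-1/2}r^{-1}\mathcal G(2r)$. Thus, for small $\nu$,
\[
\cL_N\ge\frac cnW+\mathcal G(r)-2^{-10}\mathcal G(2r)-C_n\nu^2r^3 .
\]
Multiply the inequality for $r=2^jr_0$ by $2^{-10j}$, and sum over all allowed $j\ge0$. The terms with $\mathcal G$ telescope. The last one is at most $C(\nu,n)L^{-10}N^2$, which tends to $0$ as $L\to\infty$. This proves (\ref{loc}).

\emph{Step 2: Proof of (a).} Let $\alpha^2=c/(2n)$ with $c$ from (\ref{loc}), let $r\le\nu^{-1/2}$, and put
\[
G=\prod_i\max\Big\{1,\frac r{1+d(x_i)}\Big\}^\alpha .
\]
Then $|\nabla\log G|^2\le\alpha^2W$ and $\log G\le\alpha r^2W$. By (\ref{gs}) and (\ref{loc}), $\langle G^2(\alpha^2W-\nu_*)\rangle\le0$. So at least half of $\langle G^2\rangle$ comes from the event $\alpha^2W\le2\nu_*$, and
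\begin{equation}\label{exp}
\langle G^2\rangle\le2\exp(4r^2\nu_*/\alpha).
\end{equation}
With $n=1$ and $4r$ in place of $r$, each atom in $B(x,r)$ contributes a factor of at least $2^\alpha$ to $G$. This gives (a).

Now take the $n$ points to be the coordinates of $X_0\in\Lambda^n$, and $r=\nu^{-1/5}$. Then (\ref{exp}) gives $\langle(r/2)^{2\alpha N'}\rangle\le3$, where $N'=N(B_1)$. Since $\int_{B(X_0,1)}\rho_n\le\langle N'^n\one(N'\ge n)\rangle$, we obtain the rough bound
\begin{equation}\label{rough}
M_n\le C_n\nu^{c\sqrt n},\qquad c\text{ independent of }n .
\end{equation}

\emph{Step 3: Proof of (b).} Let $S=\{1,\dots,n\}$ have positions $X$, and let $t$ be a large constant. For $0\le l\le R/(2t)$ put
\[
G_l=\Gamma\big(|X-X_0|;1+lt,1+(l+1)t\big)\,\Gamma\big(d_S;R-lt,R-(l+1)t\big).
\]
On the support of $G_l$, $\cL_N=K_n-n\nu+\cL_{N-n}\ge c$ by Lemma 1(a). So (\ref{gs}) gives
\[
\langle G_l^2\rangle\le Ct^{-2}\langle G_{l+1}^2\rangle\le\tfrac12\langle G_{l+1}^2\rangle .
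\]
Hence the expected number of $n$-tuples in $B(X_0,1)$ with $d_S>R$ is at most $e^{-cR}R^CM_n$. Summing over $R^C$ points $X_0$ proves (b).

A tuple outside $T$ either has another atom within distance $R$, or contains a component whose size is not divisible by $k$. Therefore
\begin{equation}\label{off}
[\rho_n\one_{T^c}]\prec M_{n+1};\qquad\text{in particular }M_n\prec M_{n+1}\text{ if }k\nmid n .
\end{equation}

\emph{Step 4: A mean value inequality.} Take $G=\chi(x_1,\dots,x_n)$ in (\ref{gs}), and use $\cL_{N-n}\ge0$ and $v\ge-C$. This gives
\begin{equation}\label{vec}
K_n[\chi\Phi_n]\le\int\big(|\nabla\chi|^2\rho_n+\chi^2Q\big),\qquad[Q]\le C(\nu M_n+M_{n+1}),
\end{equation}
with $Q=n\nu\rho_n+C\sum_i\int_{|x-x_i|\le1}\rho_{n+1}(X,x)\,dx$. Taking the pointwise norm of a vector valued function lowers its kinetic energy. So $u=\sqrt{\rho_n}$ satisfies
\begin{equation}\label{sub}
K_n[\chi u]\le\int\big(|\nabla\chi|^2u^2+\chi^2Q\big)\qquad\text{for all Lipschitz }\chi .
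\end{equation}

\begin{lem}
Let $n=jk$ and $R^5\le r\le1/\nu$. If $u,Q\ge0$ satisfy (\ref{sub}) on $\Lambda^n$, then
\begin{equation}\label{mv}
[u^2]\prec r^{-3j}\sup_{X_0}\int_{T\cap B(X_0,2r)}u^2+r^2\big([Q]+[u^2\one_{T^c}]\big).
\end{equation}
\end{lem}
\begin{proof}
Fix $X_0$ and $0<\eps<1$. Put $\beta=3j-2-\eps$ and $m=(R^8+|X-X_0|^2)^{1/2}$. Let $\mathcal R$ denote any quantity bounded by $C_\eps R^Cr^\eps$ times the right side of (\ref{mv}). Each $\cM_P$ has dimension $3j$. So the integrals of $m^{-\beta}Q$ and $m^{-\beta}u^2\one_{T^c}$ over $\{\delta\le2R_1\}\cap B(X_0,2r)$ are of this kind. With $t(X)$ as in Lemma 1(c), let
\[
J_1=\int_{T\cap B(X_0,2r)}m^{-\beta-2}u^2,\qquad J_2=\int_{T\cap B(X_0,3r/2)}m^{-\beta}(1+t)^{-2}u^2,
\]
and $J_2=0$ if $j=1$. Lemma 1(c) and (\ref{sub}), with $\chi=m^{-\beta/2}\zeta\,\Gamma(|X-X_0|;3r/2,2r)$, give
\begin{equation}\label{J2}
J_2\le CJ_1+\mathcal R .
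\end{equation}

Fix $P$, and let $Z$ be the orthogonal projection of $X$ on $\cM_P$. Let $z_1,\dots,z_j$ be the centres of the blocks, and let $\tau$ be their least mutual distance. Define
\[
f(Z)=m(Z)^{-\beta}\,\Gamma(|Z-X_0|;r/2,r)^2\prod_{l<l'}\Gamma\big(\log|z_l-z_{l'}|;3\log R,2\log R\big)^2 .
\]
We have $-\Delta_Zm^{-\beta}\ge\beta\eps\,m^{-\beta-2}$. The last product differs from $1$ only where $\tau\le R^3\le m/R$. Hence, on $|Z-X_0|\le r$,
\begin{equation}\label{lap}
-\Delta_Zf\ge c_\eps m^{-\beta-2}-\frac{C}{\log R}\,\frac{m^{-\beta}}{(R+\tau)^2}-Cr^{-\beta-2}.
\end{equation}
Use (\ref{sub}) with $\chi=\sqrt f\,\zeta_P$, where $\zeta_P=\Gamma(\delta_P;R_1,2R_1)$. The blocks do not interact on the support of $\chi$, so $K_n\ge-\Delta_Z$ there. Expanding the gradient and integrating by parts, we get
\[
\frac12\int(-\Delta_Zf)\,\zeta_P^2u^2\le\int f\big(|\nabla\zeta_P|^2u^2+\zeta_P^2Q\big)\le\mathcal R .
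\]
On the support of $\zeta_P$, $m(Z)$ is comparable to $m(X)$, and $1+t\le C(R+\tau)$. Insert (\ref{lap}) and sum over $P$. This gives $J_1\le C_\eps J_2/\log R+\mathcal R$. With (\ref{J2}) it follows that $J_1\le\mathcal R$ for small $\nu$. Since $m\le2R^4$ on $B(X_0,1)$, this proves (\ref{mv}).
\end{proof}

\emph{Step 5: Proof of (c).} Let $n=jk$ and $r=\nu^{-\sigma}$ with $0<\sigma<1/2$. To count $n$-tuples in $T\cap B(X_0,2r)$, fix $P$. By (a) there are $\prec1+r^2\nu^{1/2}$ choices for the last block. The expected number of choices for the other blocks is $\prec r^{3j-3}M_{n-k}$. So Lemma 4, (\ref{off}) and (\ref{vec}) give, after the term $r^2\nu M_n$ is absorbed,
\begin{equation}\label{rec}
M_n\prec\big(r^{-3}+\nu^{1/2}r^{-1}\big)M_{n-k}+r^2M_{n+k}.
\end{equation}

Replace each $M_n$ by its upper limit as $L\to\infty$. Every sequence $\nu\to0$ has a subsequence along which all the limits $\mu_j=\lim\log M_{jk}/\log\nu\in[0,\infty]$ exist. We have $\mu_0=0$, and $\mu_j\to\infty$ by (\ref{rough}). By (\ref{rec}),
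\[
\mu_j\ge\min\big\{\mu_{j-1}+\min\{3\sigma,\tfrac12+\sigma\},\ \mu_{j+1}-2\sigma\big\}.
\]
Suppose that $\mu_j$ is finite and $\mu_j\le\mu_{j-1}+x$ for some $0<x<1$. Take $\sigma$ slightly larger than $\max\{x/3,x-1/2\}$. The first entry of the minimum then exceeds $\mu_j$, and so
\[
\mu_{j+1}\le\mu_j+\max\{2x/3,\,2x-1\}.
\]
The iterates of $x\mapsto\max\{2x/3,2x-1\}$ are summable. Thus the $\mu_j$ would be bounded from this index on, a contradiction. Hence $\mu_j\ge j$ for all $j$, that is, $M_{jk}\prec\nu^j$. With (\ref{off}) this proves (c). \qed

\subsection{Proof of Lemma 3}
We first show that an approximate solution of $K\Theta=0$ is close to a multiple of $F$. The \emph{size} of a function at $X$ is its $L^2$ norm on $B(X,1)$. We use $K_P$, $\Pi$ and the estimates (\ref{id})--(\ref{ct}) from the appendix.

\begin{lem}
Let $\nu^2\le\gamma\le1$. Let $\Theta$ be a symmetric, Hilbert space valued function on the ball $|X|\le1/\nu$ in $\cX$. Suppose that $\Theta$ has size $\prec1$ and $K\Theta$ has size $\prec\gamma$. Then there is a vector $b$ with $\|b\|\prec1$ such that $\Theta-Fb$ has size $\prec(1+|X|)^2\gamma$ for $|X|\le\nu^{-1/2}$.
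\end{lem}
\begin{proof}
By (\ref{gap}) and (\ref{id}), $\Theta$ and $\nabla\Theta$ have size $\prec\gamma$ where $\delta\ge R$ and $|X|\le1/(2\nu)$. Let $m$ be the norm of $\Theta$ on $|X|\le C_0R$, with $C_0$ a large constant. Fix $P$ and put $\chi=\Gamma(\delta_P;R,2R)\,\Gamma(|y|;20R,10R)$. Then
\[
K_P(\chi\Theta)=G_1+G_2,
\]
where $G_2$ collects the terms in which the second factor of $\chi$ is differentiated. The function $G_1$ has size $\prec\gamma$. The function $G_2$ is supported in $|X|\le C_0R$ and has norm $\prec m+\gamma$. By (\ref{ct}), applied after a cutoff at $|X|\sim1/\nu$, the part $(1-\Pi)\chi\Theta$ has size $\prec\gamma+m/(1+|X|)$ for $|X|\le\nu^{-1/2}$.

Write $\Pi\chi\Theta=\varphi_P(f_1(y)+f_2(y))$, where $f_2$ is the Newton potential generated by $\Pi G_2$. Then $\|f_2(y)\|\prec(m+\gamma)/(1+|y|)$. On $|y|\le c/\nu$, $f_1$ has size $\prec1$ and $\Delta f_1$ has size $\prec\gamma$. By Bose symmetry $f_1$ is even. It follows that
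\begin{equation}\label{even}
\|f_1(y)-f_1(0)\|\prec(1+|y|)^2\gamma\qquad\text{for }|y|\le C\nu^{-1/2}.
\end{equation}
To see this, split $f_1$ into the Newton potential of $-\Delta f_1\one(|y|\le c/\nu)$ and a harmonic function. For the first part, use
\[
|y-y'|^{-1}+|y+y'|^{-1}-2|y'|^{-1}=O(|y|^2|y'|^{-3})\qquad(|y'|\ge2|y|).
\]
The second part is even and has size $\prec\nu^{-2}\gamma$, so its second derivatives are $\prec\gamma$.

The vector $f_1(0)$ depends linearly on $\Theta$ and has norm $\prec1$. For $\Theta=F$ it equals $1+o(1)$, by (\ref{F}) and by (\ref{even}) with $\gamma=\nu^2$ and $|y|\sim\nu^{-1/2}$. After subtracting $Fb$ from $\Theta$, we may thus assume that $f_1(0)=0$. Then $\Theta$ has size
\[
\prec(1+|X|)^2\gamma+\one(\delta\le R)\,\frac m{1+|X|}.
\]
Finally, use (\ref{id}) with $\Gamma(|X|;t/2,t)$ and $t=\nu^{-\eps}$, together with Lemma 1(c). This gives
\[
m^2\prec t^{-2}\|\Theta\|^2_{B(0,t)}+t^2\|K\Theta\|^2_{B(0,t)}\prec m^2/t+t^C\gamma^2,
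\]
with $C$ independent of $\eps$. Hence $m\prec\gamma$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma 3]
Let $\mathcal P$ be the total momentum of the last $N-2k$ atoms, and put $\cA=\cL_{N-2k}+\mathcal P^2/(2k)\ge0$. By translation invariance, the centre of mass energy of the first $2k$ atoms acts on $\Phi$ as $\mathcal P^2/(2k)$. The two sets of atoms do not interact on the support of $\Phi$. Thus
\begin{equation}\label{eq}
(K+\cA-2k\nu)\Phi=G,
\end{equation}
where $G$ is the commutator of the Laplacian with the cutoff in $\Phi$, applied to $\Phi_{2k}$. The operators in (\ref{eq}) commute and are bounded below, so $\Phi$ lies in the domain of each.

Let $\one_X$ be the indicator that one of the last $N-2k$ atoms is within distance $2$ of an atom of $X$. Then $G(X)=\one_XG(X)$. So $[\|G\|^2]$ is bounded by a constant times the sum of $M_n+[\|\nabla\Phi_n\|^2]$ over $2k<n\le2k+4$. By (\ref{vec}), $[\|\nabla\Phi_n\|^2]\le C(M_n+M_{n+1})$. Lemma 2(c) and (\ref{loc}) now give
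\begin{equation}\label{G}
[\|G\|^2]\prec\nu^3,\qquad\one_X\le C(\cA+\nu_*).
\end{equation}

For $8k\nu\le\lambda\le s^{-2}$, put $\Theta_\lambda=\one(\cA>\lambda)\Phi$ and $u=\|\Theta_\lambda\|$. By (\ref{G}),
\[
|\langle\Theta_\lambda,G\rangle|\le\tfrac12\langle\Theta_\lambda,\cA\Theta_\lambda\rangle+Q,\qquad Q=C(1+\nu_*/\lambda)\|G\|^2 .
\]
So (\ref{eq}) gives, pointwise in $X$,
\begin{equation}\label{hi}
\operatorname{Re}\langle\Theta_\lambda,K\Theta_\lambda\rangle\le Q-\tfrac14\lambda u^2 .
\end{equation}
Since $u$ is translation invariant, (\ref{id}) shows that (\ref{sub}) holds, even with $Q-\lambda u^2/4$ in place of $Q$.

Put $\mu=(1+\nu^{1/2}/\lambda)\nu^3$. As $u^2\le\rho_{2k}$, we have $[Q]+[u^2\one_{T^c}]\prec\mu$. Choosing $\chi=\zeta\,\Gamma(|X-X_0|;2r,3r)$ and using $K_{2k}\ge0$, we find
\[
\lambda\int_{T\cap B(X_0,2r)}u^2\prec r^6\big(r^{-2}[u^2]+\mu\big).
\]
Insert this in Lemma 4 with $r=\lambda^{-1/2}\nu^{-\eps}$, and absorb the term with $[u^2]$. Uniformly in $\lambda$, this yields
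\begin{equation}\label{tail}
[\|\Theta_\lambda\|^2]\prec(\lambda+\nu^{1/2})\lambda^{-2}\nu^3 .
\end{equation}

Split $\Phi=\Phi'+\Phi''$ with $\Phi'=\one(\cA\le s^{-2})\Phi$. Summing (\ref{tail}) over dyadic $\lambda$ gives $[\|\cA\Phi'\|^2]\prec s^{-2}\nu^3$. By (\ref{G}), the same bound holds for $\one(\cA\le s^{-2})G$. So (\ref{eq}) shows that Lemma 5 applies to $\Phi'$ with $\gamma=s^{-1}\nu^{3/2}$. Let $b$ be the vector that it provides.

On $\Omega$, both $\Phi'-Fb$ and $\Phi''$ have size $\prec s\nu^{3/2}$. Their restrictions to $T^c$ have size $\prec\nu^{3/2}$, by Lemma 2(c) and (\ref{gap}). The set $\Omega$ is covered by $\prec s^3$ unit balls. Apply (\ref{id}) with $\chi=\kappa\zeta$ to each of the two functions, using (\ref{hi}) for $\Phi''$. Each then contributes $\prec s^3\nu^3$ to $\cD$. Finally,
\[
cs^3\|b\|^2\le\|\zeta Fb\|^2_{L^2(\Omega)}\prec s^3\nu^2+s^5\nu^3,
\]
so $\|b\|^2\prec\nu^2$.
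\end{proof}

\subsection{Proof of Theorem 2}
\begin{proof}
Call a pair of points a \emph{bond} if $u=-1$ on it, and a \emph{conflict} if $u=\alpha$. Five points of $\R^3$ cannot all be at mutual distance $1$. So for small $\sigma<1/2$, no five points are mutually bonded. A \emph{tetrahedron} is a set of four mutually bonded points with no other point within distance $6$.

Consider $N$ points with $\gamma$ conflicts. Mark a point if a member of some conflict lies within distance $2$ of it. The points bonded to an unmarked point are in no conflict, so they are bonded to each other. Hence an unmarked point has at most three bonds, and if it has three it lies in a tetrahedron.

Divide space into cubes of diameter $1/2$, with occupation numbers $m_l$. Then $\sum m_l(m_l-1)\le2\gamma$, and the marked points and their partners lie in at most $C\gamma$ cubes. So the marked points have at most $C\gamma$ bonds in total. Let $N'$ points lie in no tetrahedron. For large $\alpha\geq3$ we obtain
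\begin{equation}\label{cl}
\#\text{bonds}\le\tfrac32N-\tfrac12N'+C\gamma,\qquad\sum_{i<j}u(x_i-x_j)\ge-\tfrac32N+\tfrac12N'+\gamma .
\end{equation}

A trial function supported on tetrahedra gives $E_4\le-6\lambda+C$, with $C$ independent of $\lambda$. Since $E_j\ge-\lambda j(j-1)/2$, condition (i) holds for large $\lambda$. Also $h\ge\lambda/2$ on functions supported in $\diam S>2$. So the IMS formula gives, for $l\ge2$,
\[
\one(\diam S>l+1)\le C\lambda^{-1}\big(h+\one(\diam S>l)\big).
\]
By iteration, (\ref{stretch}) holds for all integers $t\ge3$, with $c=1$ and with $C/\lambda$ in place of $C$.

Toss the coins (\ref{coin}) for all $4$-sets, with $t_0=2$. No bond leaves a selected set. Let $\gamma'$ be the number of conflicts that leave a selected set, and let $\gamma$ be the number of conflicts among the $N_\omega$ remaining atoms. A tetrahedron of the remaining configuration was not selected, so it has $d_S<4$ and takes part in one of the $\gamma'$ conflicts. Thus $N_\omega\le N'+4\gamma'$, where $N'$ refers to the remaining atoms. Dropping their kinetic energy and using (\ref{cl}), we get
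\[
K_N\ge\sum_\omega\chi_\omega\Big(\sum_{S\in\omega}K_S+\frac\lambda4N_\omega+\lambda\gamma+\lambda\gamma'\Big)\chi_\omega-\text{cost}.
\]

The sets not in $\omega$ cost at most $CN_\omega$. A selected set with $m_S\le3$ has a cost only if $d_S<6$, so these sets cost at most $C\gamma'$. For a selected set with $m_S>3$, the estimate of (\ref{dyad}) with $t_2=3$ bounds the cost by $C\lambda^{-1}K_S$. So for large $\lambda$ the cost is absorbed, and (\ref{coer}) holds. This implies Lemma 1(d).

Selected atoms do not contribute to $D_1$. Hence $D_1\le C(N_\omega+\gamma)$ by (\ref{cl}), and $D_1\le CK_N$. Counting pairs of cubes of diameter $1$ gives, for $\ell\geq1$,
\[
D_\ell\le C\ell^3\big(\#\{i:n_i(\ell)>4\}+D_1\big).
\]
This proves (ii).
\end{proof}

\section{Appendix}
\emph{The scattering solution.} Let $\Theta$ lie locally in the domain of $K$, and let $\chi$ be a real Lipschitz function of compact support. Then
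\begin{equation}\label{id}
K[\chi\Theta]=\operatorname{Re}\langle\chi^2\Theta,K\Theta\rangle+\|\Theta\nabla\chi\|^2 .
\end{equation}
Since $v$ is bounded below, this controls local norms of $\nabla\Theta$ by those of $\Theta$ and $K\Theta$.

If each of $2k$ atoms has $n_i(\ell)\ge k$, then $\delta\le C\ell$. So by Lemma 1(e), there is $t_*$ such that $K\ge c$ on functions supported in $\delta>t_*$. Iterating (\ref{id}) over concentric balls whose radii differ by a large constant, we obtain the Agmon estimate
\begin{equation}\label{gap}
\|\Theta\|_{B(X,1)}\le C\|K\Theta\|_{B(X,t)}+Ce^{-ct}\|\Theta\|_{B(X,t)}\qquad(1\le t\le\delta(X)-t_*).
\end{equation}

Let $K_P=-(2/k)\Delta_y+h_1+h_2$ be $K$ without the interaction between the blocks of $P$. Let $\Pi$ be the projection on $\varphi_P$ in the internal variables. Then $K_P+\Pi\ge c$. As $\varphi$ decays exponentially, the Combes--Thomas argument gives, for any two sets $\Sigma,\Sigma'$,
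\begin{equation}\label{ct}
\|\one_\Sigma(K_P+\Pi)^{-1}(1-\Pi)\one_{\Sigma'}\|\le Ce^{-c\operatorname{dist}(\Sigma,\Sigma')}.
\end{equation}
This controls $(1-\Pi)\Theta$ in terms of $K_P\Theta$, because $(K_P+\Pi)(1-\Pi)=(1-\Pi)K_P$.

By Lemma 1(c), $K\ge c(1+|X|)^{-2}$. So if $(1+|X|)G\in L^2$, the equation $K\Theta=G$ has a solution in $(1+|X|)L^2$, namely a weak limit of $(K+\eps)^{-1}G$. By (\ref{id}) with $\chi=\Gamma(|X|;t,2t)$ and $t\to\infty$, it is unique in that space.

Choose smooth rotation invariant cutoffs $\chi_P$, related to each other by permutations. We require that $\chi_P$ be supported where the blocks of $P$ do not interact. For large $|X|$ it is to be homogeneous of degree $0$, equal to $1$ on a narrow cone around $\cM_P$, and supported in a slightly wider cone. With $F_0=\sum_P\chi_P\varphi_P$, the function $KF_0$ is rapidly decreasing. Hence there is a unique $F\in F_0+(1+|X|)L^2$ with $KF=0$. By uniqueness, $F$ is real, symmetric and rotation invariant.

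By (\ref{gap}) and (\ref{id}), $F$ and $\nabla F$ decrease rapidly outside the narrow cones. So $K_P(\chi_PF)$ is rapidly decreasing, and by (\ref{ct}) so is $(1-\Pi)\chi_PF$. Write $\Pi\chi_PF=\varphi_Pf(y)$. Then $f$ is radial, $f-1\in(1+|y|)L^2$, and $\Delta f$ is rapidly decreasing. By Newton's theorem, $f=1-a/|y|$ at infinity, up to a rapidly decreasing error. This proves (\ref{F}). Two solutions of the form (\ref{F}) differ by an element of $(1+|X|)L^2$, so they coincide.

\medskip
\emph{Boundary conditions.} First define $e(\rho)$ and $p(\nu)$ with Dirichlet conditions. The standard argument of placing boxes side by side \cite{Ru} shows that the limit exists, that $\rho e(\rho)$ is convex, and that $K_N\ge\nu N-p(\nu)(\ell+1)^3$ in a cube of side $\ell$. By (\ref{super}), $p(\nu)\le C\nu^2$ for small $\nu\geq0$.

Now divide the torus into eight equal cubes. Localize each atom to one of them, enlarged by $1$ on each side, and average over translations. The cost and the neglected interactions amount to at most $C(N+D_1)/L$. By (ii), a fraction $O(1/L)$ of the energies in the cubes absorbs the term $D_1/L$. This proves (\ref{torus}). Conversely, Dirichlet states are trial states on a torus whose side is larger by $1$. So at small density both boundary conditions give the same $e(\rho)$, and $\mathcal E/L^3\to-p(\nu)$.

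\end{document}
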